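\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\NChow}{NChow}
\DeclareMathOperator{\NNum}{NNum}
\DeclareMathOperator{\Num}{Num}
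\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\colim}{colim}

\newcommand{\perf}{\mathsf{perf}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\Kt}{K^{\mathrm{top}}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\too}{\longrightarrow}

\begin{document}

\title[Noncommutative motives, noetherian hearts, and purity]{Noncommutative motives,\\ noetherian hearts,\\ and purity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14A22, 14C15, 14C30, 19D55, 19E15}
\keywords{Noncommutative motives, topological $K$-theory, Hodge structures, stability conditions}

\begin{abstract}
In this article we develop the theory of weights for complex dg categories which admit a bounded $t$-structure with noetherian heart, for instance those with a Bridgeland stability condition. We prove that their topological $K$-groups $\Kt_n$ are ind-mixed Hodge structures of weights $\geq -n$. In the smooth and proper case we extract from them a pure polarizable Hodge structure, cut out of the cohomology of a smooth projective variety. It follows that, for these categories, the surjectivity half of Blanc's lattice conjecture already implies the purity and polarizability conjectures of Katzarkov-Kontsevich-Pantev and the noncommutative Weil conjecture for the reductions of a suitable model. The lattice conjecture itself is not proved here in general. We do obtain all these conjectures unconditionally for smooth and proper sheaves of coherent algebras, by showing that their noncommutative Chow motives are direct summands of motives of smooth projective varieties.
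\end{abstract}

\maketitle

\section{Introduction}
In noncommutative algebraic geometry the role of smooth projective varieties is played by the smooth and proper dg categories. Their motives were organized into a category $\NNum(k)_\bbQ$ by Marcolli and Tabuada \cite{MT}, who showed that it is abelian semi-simple when $k$ is a field of characteristic zero, and that it receives a fully-faithful functor
$$R_\cN: \Num(k)_\bbQ/_{\!-\otimes\bbQ(1)} \too \NNum(k)_\bbQ$$
from Grothendieck's numerical motives modulo Tate twists. This leaves open how much larger the target is, and which of the deeper properties of classical motives (Hodge structures, polarizations, weights of Frobenius) survive in it. Throughout the article the base field is $\bbC$.

\subsection*{Three conjectures}
Let $\cA$ be a smooth and proper dg category. Its periodic cyclic homology $HP_n(\cA)$ carries a Hodge filtration $F$ (see \S\ref{sub:cyclic}). Blanc \cite{Blanc} constructed a topological $K$-theory and a Chern character
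\begin{equation}\label{eq:chern}
\ch: \Kt_n(\cA)\otimes \bbC \too HP_n(\cA)\,.
\end{equation}
His {\em lattice conjecture} \cite[Conj.~1.7]{Blanc} asserts that \eqref{eq:chern} is bijective. The {\em purity and polarizability conjectures} of Katzarkov-Kontsevich-Pantev \cite[\S2.2]{KKP} assert, in the $\bbZ$-graded setting, that the resulting rational structure and the filtration $F$ make $HP_n(\cA)$ a pure polarizable Hodge structure of weight $-n$. Finally, for a smooth and proper dg category over $\bbF_q$, the {\em noncommutative Weil conjecture} of Kontsevich \cite{Kontsevich}, in the form given by Tabuada \cite{TabWeil}, asserts that the eigenvalues of Frobenius on $TP_0[1/p]$, resp. $TP_1[1/p]$, are algebraic numbers whose complex conjugates all have absolute value $1$, resp. $\sqrt{q}$.

These statements hold for admissible subcategories of smooth projective varieties, where they are inherited from the ambient variety; see Perry \cite[\S5]{Perry} for the Hodge structure. By Raedschelders-Stevenson \cite{RS} this covers connective dg algebras. Halpern-Leistner and Pomerleano \cite{HLP} proved purity for many quotient stacks and Landau-Ginzburg models, and Konovalov \cite{Konovalov} established further cases of the lattice conjecture. In all of these works a commutative space, or a finite dimensional algebra, is available from the start.

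\subsection*{Motivating questions}
We are interested in what can be said when no such space is given.

\medbreak

{\em Question A:} \textit{Which intrinsic property of a dg category is responsible for purity?}

{\em Question B:} \textit{Are the three conjectures above independent of each other?}

{\em Question C:} \textit{When does a noncommutative motive come from a smooth projective variety?}

\medbreak

Our answers are based on the following notion.

\begin{definition}\label{def:noetherian}
A dg category is {\em noetherian} if its category of perfect modules admits a bounded $t$-structure whose heart is a noetherian abelian category.
\end{definition}

The bounded derived category of any noetherian abelian category is noetherian. This includes the noncommutative projective schemes of Artin-Zhang \cite{AZ}. A dg category with a Bridgeland stability condition, satisfying the support property with respect to a lattice of finite rank, is also noetherian. Indeed, by \cite{Bridgeland} the central charge can be deformed so as to take values in $\bbQ\oplus i\bbQ$, and then the heart is noetherian by \cite[Prop.~5.0.1]{AP}. None of the structures constructed below depends on the choice of the $t$-structure.

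\subsection*{Weights and purity}
We write $V_n(\cA):=\Kt_n(\cA)\otimes\bbQ$. For a smooth projective variety $X$ (not necessarily connected) this is $\bigoplus_j H^{2j-n}(X,\bbQ(j))$, which is pure of weight $-n$. A {\em correspondence} from a smooth and proper dg category $\cA$ to a dg category $\cB$ is an element of $K_0(\cA^\op\otimes\cB)$. We identify $X$ with its dg category $\perf(X)$ of perfect complexes.

\begin{theorem}\label{thm:weights}
Let $\cA$ be a noetherian dg category. Then $V_n(\cA)$ is canonically a filtered colimit of graded-polarizable mixed Hodge structures, and its weights are $\geq -n$. The subspace $W_{-n}V_n(\cA)$ is the union of the images of the groups $V_n(X)$ under all correspondences from smooth projective varieties $X$ to $\cA$.
\end{theorem}

It is not known whether $V_n(\cA)$ is finite dimensional, even for $\cA$ smooth and proper. As in the passage from Chow motives to numerical motives, we therefore discard the classes which no test detects.

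\begin{definition}\label{def:null}
Let $\cA$ be smooth and proper. A class in $V_n(\cA)$ is {\em null} if it is sent to zero by every correspondence from $\cA$ to a smooth projective variety. We denote by $H_n(\cA)$ the quotient of $V_n(\cA)$ by the null classes.
\end{definition}

Clearly $H_n(X)=V_n(X)$. Our answer to Question A is the following.

\begin{theorem}\label{thm:purity}
Let $\cA$ be a smooth, proper and noetherian dg category. Then $H_n(\cA)$ is a finite dimensional, pure and polarizable Hodge structure of weight $-n$, functorial with respect to correspondences between such categories, and
\begin{equation}\label{eq:bound}
\dim \mathrm{gr}_F^p (H_n(\cA)\otimes\bbC) \leq \dim HH_{n+2p}(\cA)\,.
\end{equation}
Moreover, there exist a smooth projective variety $X$ and correspondences
\begin{equation}\label{eq:ab}
X \stackrel{a}{\too} \cA \stackrel{b}{\too} X
\end{equation}
such that, for every $n$, the map $a_\ast: V_n(X)\to H_n(\cA)$ is surjective and the map $b_\ast: H_n(\cA)\to V_n(X)$ is injective.
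\end{theorem}

\subsection*{Relationship between the conjectures}
The next two results answer Question B for noetherian categories. They reduce the purity, polarizability and Weil conjectures to the existence of sufficiently many algebraic families of objects.

\begin{theorem}\label{thm:equivalence}
For a smooth, proper and noetherian dg category $\cA$ the following conditions are equivalent:
\begin{itemize}
\item[(i)] The Chern character \eqref{eq:chern} is surjective for every $n$.
\item[(ii)] There exist a smooth projective variety $X$ and a correspondence from $X$ to $\cA$ which is surjective on Hochschild homology.
\item[(iii)] We have $\dim H_0(\cA)+\dim H_1(\cA)=\sum_m\dim HH_m(\cA)$.
\item[(iv)] The Chern character induces isomorphisms $H_n(\cA)\otimes\bbC\simeq HP_n(\cA)$ which identify the Hodge filtrations on both sides.
\end{itemize}
In particular, condition {\rm (i)} implies the purity and polarizability conjectures for $\cA$.
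\end{theorem}

\begin{corollary}\label{cor:weil}
Assume that $\cA$ satisfies the conditions of Theorem~\ref{thm:equivalence}. Then $\cA$ has a smooth and proper model over a finitely generated subring $R\subset\bbC$ whose fibers over all closed points satisfy the noncommutative Weil conjecture.
\end{corollary}

\subsection*{Relationship with classical motives}
Recall from \cite{MT2} the noncommutative standard conjectures. Conjecture $C_{NC}(\cA)$ says that the projector of $HP_0(\cA)\oplus HP_1(\cA)$ onto its even part is induced by a rational correspondence. Conjecture $D_{NC}(\cA)$ says that numerically trivial elements of $K_0(\cA)_\bbQ$ vanish in $HP_0(\cA)$. A first answer to Question C is the following.

\begin{corollary}\label{cor:standard}
Let $\cA$ be a smooth, proper and noetherian dg category.
\begin{itemize}
\item[(a)] The classical Hodge conjecture implies that every Hodge class in $H_0(\cA)$ comes from $K_0(\cA)_\bbQ$.
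\item[(b)] Assume the conditions of Theorem~\ref{thm:equivalence}, and assume that homological and numerical equivalence agree on smooth projective complex varieties. Then $C_{NC}(\cA)$ and $D_{NC}(\cA)$ hold, and the numerical motive of $\cA$ is a direct summand of an object in the image of $R_\cN$.
\end{itemize}
\end{corollary}

For noncommutative spaces which are finite over a commutative one we obtain an unconditional answer, with integral coefficients and without passing to any equivalence relation.

\begin{theorem}\label{thm:finite}
Let $S$ be a separated scheme of finite type and $\Lambda$ a coherent sheaf of $\cO_S$-algebras such that the dg category $\cA=\perf(S,\Lambda)$ is smooth and proper. Then there exist a smooth projective variety $X$ and correspondences \eqref{eq:ab} with $a\circ b=\id$ in $K_0(\cA^\op\otimes\cA)$. In particular, $\cA$ satisfies the lattice, purity and polarizability conjectures, as well as the conclusion of Corollary~\ref{cor:weil}.
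\end{theorem}

Here $S$ may be singular, non-reduced and non-projective, and no assumption is made on the ramification of $\Lambda$. Typical examples are orders of finite global dimension and noncommutative resolutions of proper varieties.

\subsection*{Scope and method}
We do not prove that the conditions of Theorem~\ref{thm:equivalence} always hold. That is the surjectivity half of the lattice conjecture for noetherian categories, and it is left open. Theorems~\ref{thm:weights}, \ref{thm:purity}, \ref{thm:equivalence} and \ref{thm:finite} depend on no conjecture.

Several known ideas enter the proofs. That topological $K$-theory is the realization of a commutative motivic object, in general not a compact one, is due to Blanc-Robalo-To\"en-Vezzosi \cite{BRTV} and Antieau-Heller \cite{AH}; see also Matsumoto \cite{Matsumoto}. The mere existence of a mixed Hodge structure on $V_n(\cA)$ can be deduced from their work. What we add is the control of its weights, and the comparison with the filtration coming from cyclic homology. The link between negative $K$-theory and Bondarko's weight structures \cite{Bondarko} on noncommutative motives was made by Tabuada \cite{TabWeight}. The $t$-structures of \S\ref{sec:hearts} are those of Abramovich-Polishchuk \cite{AP,Polishchuk}, who treated derived categories of varieties. The final step follows Deligne \cite{Deligne}: a morphism from weights $\geq w$ to weights $\leq w$ has pure image.

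\section{Dg categories and their invariants}\label{sec:prelim}
This section fixes notation and states the results which we quote. All dg categories are $\bbC$-linear and are considered up to derived Morita equivalence. We regard them as small idempotent complete $\bbC$-linear stable $\infty$-categories, and tensor products are idempotent completed.

\subsection{Localizing motives}\label{sub:motives}
Let $U$ be the universal localizing invariant which preserves filtered colimits, and let $\Mot$ be its target; see \cite{BGT,CT,HSS}. The functor $U$ is symmetric monoidal and the unit of $\Mot$ is compact. For $M\in\Mot$ we write $K(M)$ for the spectrum of maps from the unit to $M$; when $M=U(\cB)$ this is the non-connective $K$-theory of $\cB$. If $\cA$ is smooth and proper, then $U(\cA)$ is dualizable, hence compact, with dual $U(\cA^\op)$, and
\begin{equation}\label{eq:hom}
\Hom_{\Mot}(U(\cA)[i],U(\cB))\simeq K_i(\cA^\op\otimes\cB) \qquad (i\in\bbZ)\,.
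\end{equation}
For $X$ smooth and projective, $U(X)$ is self-dual. The functor $U$ is also universal among localizing invariants which preserve $\omega_1$-filtered colimits; see \cite{RSW} and, over a general base, \cite{Efimov}. Hence the invariants below, and the natural transformations between them, extend to exact functors on $\Mot$ and to natural transformations between these.

\subsection{Cyclic homology}\label{sub:cyclic}
Let $u$ be the periodicity operator, of homological degree $-2$. Put $F^p:=HC^-[-2p]$, mapped to $HP$ by $u^p$. The {\em Hodge filtration} $F^pHP_n(M)$ is the image of $\pi_nF^p(M)$. On dualizable motives $HH$ and $HP$ are finite dimensional and symmetric monoidal, and so they commute with duals. We write $\dim HH$ for $\sum_m\dim HH_m$ and $\dim HP$ for $\dim HP_0+\dim HP_1$. The same convention applies to the $2$-periodic theories $V$, $H$ and $TP[1/p]$, and to ranks of maps. By Kaledin's degeneration theorem \cite{Kaledin},
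\begin{equation}\label{eq:kaledin}
\dim HP(\cA)=\dim HH(\cA)\qquad\text{for $\cA$ smooth and proper.}
\end{equation}

\subsection{Topological $K$-theory}\label{sub:top}
Blanc's $\Kt(M)$ is obtained by inverting the Bott element in the topological realization of the presheaf $Y\mapsto K(M\otimes U(Y))$ on affine schemes of finite type. It preserves colimits in $M$. The realization depends only on the restriction of the presheaf to smooth schemes \cite[\S3]{Blanc}. Therefore
\begin{equation}\label{eq:smoothtest}
K(M\otimes U(Y))=0\ \text{ for all smooth affine } Y \quad\Longrightarrow\quad \Kt(M)=0\,.
\end{equation}
Let $X$ be smooth and projective. Then $\Kt(X)$ is the topological $K$-theory of $X(\bbC)$ and \eqref{eq:chern} is the classical Chern character \cite{Blanc}. The maps $\pi_nF^p(X)\to HP_n(X)$ are injective, they define the usual Hodge filtration of $\bigoplus_jH^{2j-n}(X,\bbQ(j))$, and $\mathrm{gr}^p_FHP_n(X)=HH_{n+2p}(X)$; see \cite{Weibel}. A correspondence between smooth projective varieties thus acts on $V_n$ by a morphism of Hodge structures. Such morphisms are strict, and so
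\begin{equation}\label{eq:ranks}
\text{it has the same rank on $V$, on $HP$ and on $HH$.}
\end{equation}

\subsection{$K$-theory and hearts}\label{sub:heart}
Let $\cB$ have a bounded $t$-structure with noetherian heart $\cH$. Then $K_i(\cB)=0$ for $i<0$, by Antieau-Gepner-Heller \cite[Thm.~1.2]{AGH}. For $i\geq0$ we have $K_i(\cB)\simeq K_i(\cH)$, naturally with respect to $t$-exact functors, by Barwick's theorem of the heart \cite{Barwick}.

\section{Noetherian hearts, base change, and d\'evissage}\label{sec:hearts}
In this section we show that $K$-theory with coefficients in a noetherian dg category behaves like the $K$-theory of a regular scheme.

A {\em smooth pair} $(S,\Lambda)$ consists of a separated scheme $S$ of finite type and a coherent $\cO_S$-algebra $\Lambda$ such that, for every affine open $S'\subset S$, the algebra $\Lambda(S')$ is smooth, {\em i.e.} perfect as a bimodule over itself. An example is $(S,\cO_Z)$ with $Z\subset S$ a smooth closed subscheme. For a closed subset $Z\subset S$ we write $\perf_Z(S,\Lambda)$ for the dg category of perfect complexes of $\Lambda$-modules supported on $Z$. For every open $S'\subset S$, the Thomason-Neeman localization theorem \cite{Neeman} gives an exact sequence of dg categories
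\begin{equation}\label{eq:localization}
\perf_{Z\setminus S'}(S,\Lambda)\too\perf_Z(S,\Lambda)\too\perf_{Z\cap S'}(S',\Lambda)\,,
\end{equation}
which stays exact after tensoring with any dg category.

\begin{proposition}\label{prop:basechange}
If $\cB$ is noetherian and $(S,\Lambda)$ is a smooth pair, then $\cB\otimes\perf_Z(S,\Lambda)$ is noetherian.
\end{proposition}
\begin{proof}
Fix a bounded $t$-structure on $\cB$ with noetherian heart $\cH$. It extends to a $t$-structure on $\Ind(\cB)$ compatible with filtered colimits. The heart of the latter is the Grothendieck category $\Ind(\cH)$, whose noetherian objects are those of $\cH$; see \cite[\S2]{AGH}.

For a $\bbC$-algebra $A$, let $\cD_A$ be the category of $A$-modules in $\Ind(\cB)$, with the $t$-structure for which the forgetful functor is $t$-exact. Its heart consists of the $A$-modules in $\Ind(\cH)$. Its category of compact objects is $\cB\otimes\perf(A)$, the thick subcategory generated by the objects $E\otimes A$ with $E\in\cH$. These objects also generate the connective part of $\cD_A$ under colimits and extensions. Every noetherian object of the heart is a quotient of some $E\otimes A$. Call an object of $\cD_A$ {\em coherent} if it is bounded and its cohomology objects are noetherian. Coherent objects form a thick subcategory. We will show, in the cases which concern us, that the objects $E\otimes A$ are noetherian and that noetherian objects of the heart are compact. This means that compact and coherent objects coincide.

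\smallskip

{\em Step 1: $A=\bbC[t]$.} Let $N$ be a $\bbC[t]$-submodule of $E\otimes\bbC[t]$, and put $N_d:=N\cap(E\otimes\bbC[t]_{\leq d})\in\cH$. Taking leading coefficients identifies the quotients $N_d/N_{d-1}$ with an increasing chain of subobjects of $E$. Hence there is $d\geq1$ such that $t:N_e/N_{e-1}\to N_{e+1}/N_e$ is an isomorphism for all $e\geq d$. Consider the complex of $\bbC[t]$-modules
\begin{equation}\label{eq:resolution}
0\too N_{d-1}\otimes\bbC[t]\xrightarrow{\ t\otimes1-1\otimes t\ }N_d\otimes\bbC[t]\too N\too0\,.
\end{equation}
Filter its three terms, for $m\geq0$, by $N_{d-1}\otimes\bbC[t]_{<m}$, $N_d\otimes\bbC[t]_{\leq m}$ and $N_{d+m}$. The graded piece for $m=0$ is the identity of $N_d$. For $m\geq1$ it is, up to sign, the sequence
$$0\too N_{d-1}\too N_d\stackrel{t^m}{\too}N_{d+m}/N_{d+m-1}\too0\,,$$
which is exact by the choice of $d$. So \eqref{eq:resolution} is exact, and $N$ is compact and generated by $N_d$. If $N$ is the union of an increasing chain of submodules, then one of them contains the noetherian object $N_d$ and so equals $N$. Thus $E\otimes\bbC[t]$ is noetherian. Its quotients are compact because its submodules are.

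It follows that the $t$-structure of $\cD_{\bbC[t]}$ restricts to a bounded $t$-structure with noetherian heart on $\cB\otimes\perf(\bbC[t])$. Its ind-extension is the $t$-structure we started with, since both connective parts are generated by the objects $E\otimes\bbC[t]$. By induction we obtain the claim for every polynomial algebra $P=\bbC[t_1,\ldots,t_r]$.

\smallskip

{\em Step 2: $A$ is smooth and is a finite algebra over such a $P$.} The object $E\otimes A$ is a quotient of a finite sum of copies of $E\otimes P$. So it is noetherian over $P$, and {\em a fortiori} over $A$. A noetherian object $N$ of the heart of $\cD_A$ is therefore noetherian over $P$, hence compact in $\cD_P$ by Step 1. Consequently $N\otimes^\bbL_PA$ is compact in $\cD_A$.

Since $A$ is a perfect $P$-module, all terms of the bar resolution of $A$ relative to $P$ lie in the thick subcategory of bimodules generated by $A\otimes_P^\bbL A$. The bimodule $A$ is the colimit of the finite stages of this resolution. Being compact, it is a retract of one of them, and so it lies in the same thick subcategory. Applying $N\otimes^\bbL_A-$, we see that $N$ lies in the thick subcategory generated by $N\otimes^\bbL_PA$. Hence $N$ is compact.

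\smallskip

{\em Step 3: the general case.} Choose a finite affine open cover of $S$. The category $\Ind(\cB\otimes\perf(S,\Lambda))$ is the finite limit of the categories $\cD_{\Lambda(S')}$, where $S'$ runs through the intersections of members of the cover. The restriction functors are $t$-exact by flatness, so the $t$-structures glue. An object is compact if and only if all its restrictions are compact. By Step 2 this holds if and only if all its restrictions are coherent. We obtain a bounded $t$-structure with noetherian heart on $\cB\otimes\perf(S,\Lambda)$. It restricts to $\cB\otimes\perf_Z(S,\Lambda)$, which by \eqref{eq:localization} is the kernel of the $t$-exact functor of restriction to $S\setminus Z$.
\end{proof}

By \S\ref{sub:heart} we conclude that
\begin{equation}\label{eq:negative}
K_i(\cB\otimes\perf(X))=0\qquad\text{for $i<0$, $\cB$ noetherian and $X$ a smooth variety.}
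\end{equation}

\begin{proposition}\label{prop:devissage}
Let $(S,\Lambda)$ be a smooth pair and $Z\subset S$ a closed subset with ideal sheaf $I_Z$. Let $I\subset\Lambda$ be a coherent two-sided ideal which contains $I_Z\Lambda$, is nilpotent modulo $I_Z\Lambda$, and is such that $(S,\Lambda/I)$ is a smooth pair. Then, for every noetherian dg category $\cB$, restriction of scalars induces an equivalence
$$K(\cB\otimes\perf(S,\Lambda/I))\stackrel{\sim}{\too}K(\cB\otimes\perf_Z(S,\Lambda))\,.$$
\end{proposition}
\begin{proof}
Restriction of scalars is $t$-exact and preserves coherent objects, hence compact ones. Let $N$ belong to the heart of the target. If $f$ is a section of $I_Z$ over an affine open, then $N[1/f]=0$ there. So on this open $N$ is the union of the kernels of the powers of $f$, and being noetherian it is killed by one of these powers. It follows that $N$ is killed by a power of $I$. The heart of the source is the full subcategory of objects killed by $I$. It is closed under subobjects, quotients and finite sums, and it contains the graded pieces of the finite filtration $I^jN$. We conclude by Quillen's d\'evissage theorem \cite[\S5, Thm.~4]{Quillen} and \S\ref{sub:heart}.
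\end{proof}

\section{Cells and weights}\label{sec:cells}
Let $\cG\subset\Mot$ be the smallest full stable subcategory containing $U(X)$ for every smooth projective variety $X$. Its objects are dualizable, and on them the Chern character $V_n\otimes\bbC\to HP_n$ is an isomorphism. In this section we construct the Hodge realization of $\cG$ directly in terms of cyclic homology. By \eqref{eq:hom} and \eqref{eq:negative},
\begin{equation}\label{eq:orthogonal}
\Hom_{\Mot}(U(X)[i],U(Y)[j])=K_{i-j}(X\times Y)=0\qquad\text{for } i<j\,.
\end{equation}

A {\em cell structure} on $G\in\cG$ is a finite sequence
$$0=G_{\leq r-1}\too G_{\leq r}\too\cdots\too G_{\leq s}=G$$
in which the cofiber of $G_{\leq i-1}\to G_{\leq i}$ is $U(X_i)[i]$, with $X_i$ smooth and projective (possibly empty). We then say that $G$ has cells in degrees between $r$ and $s$. Every $G\in\cG$ has a cell structure; compare with \cite[\S4.3]{Bondarko}. Indeed, $G$ is a finite iterated extension of shifts of motives of smooth projective varieties. If a layer $U(Y)[j]$ sits directly above a layer $U(X)[i]$ with $j\leq i$, then the extension between them splits by \eqref{eq:orthogonal}. So the two layers can be interchanged, or merged if $i=j$.

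Given a cell structure, we define $W_{i-n}V_n(G)$ as the image of $V_n(G_{\leq i})$. For any morphism $G\to G'$, the composite $G_{\leq i}\to G'\to G'/G'_{\leq i}$ vanishes by \eqref{eq:orthogonal}. Hence all morphisms preserve $W$. In particular, $W$ does not depend on the cell structure.

\begin{proposition}\label{prop:mhs}
For $G\in\cG$ the maps $\pi_nF^p(G)\to HP_n(G)$ are injective, and $(V_n(G),W,F)$ is a graded-polarizable mixed Hodge structure, functorial in $G$.
\end{proposition}
\begin{proof}
Functoriality is clear. We argue by induction on the number of layers; the case of one layer is \S\ref{sub:top}. Consider the triangle $G'\to G\to G''$ with $G'=G_{\leq s-1}$ and $G''=U(X_s)[s]$, and the boundary maps
$$\partial_n:V_n(G'')\too V_{n-1}(G')\,.$$
The source is pure of weight $s-n$ and the target has weights $\leq s-n$, so $\partial_n$ preserves $W$. It preserves $F$ by naturality. Hence it is a morphism of mixed Hodge structures, and so it is strict for $F$ by \cite[Thm.~2.3.5]{Deligne}.

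Let $z\in\pi_nF^p(G)$ map to zero in $HP_n(G)$. By injectivity for $G''$, it comes from an element $z'$ of $\pi_nF^p(G')=F^pHP_n(G')$. This element lies in the image of $\partial_{n+1}$. By strictness it is the boundary of an element of $\pi_{n+1}F^p(G'')$, and so $z=0$. This proves the injectivity for $G$.

The long exact sequence for $HP$ therefore stays exact after applying $F^p$. Consequently, in the short exact sequence
$$0\too\mathrm{coker}(\partial_{n+1})\too V_n(G)\too\ker(\partial_n)\too0$$
the filtration $F$ of the middle term induces the given Hodge filtrations of the outer terms. The left term is $W_{s-1-n}V_n(G)$ and is a graded-polarizable mixed Hodge structure for the induced filtration $W$. The right term is pure and polarizable of weight $s-n$. This completes the induction.
\end{proof}

\begin{lemma}\label{lem:strict}
Let $G\to G'$ be a morphism in $\cG$, where $G$ has cells in degrees $\geq0$ and $G'$ has cells in degrees $\leq0$. Then $V_n(G)$ and $V_n(G_{\leq0})=V_n(X_0)$ have the same image in $V_n(G')$.
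\end{lemma}
\begin{proof}
We have $V_n(G')=W_{-n}V_n(G')$, and morphisms of mixed Hodge structures are strict for $W$.
\end{proof}

\begin{lemma}\label{lem:truncate}
If $\cA$ is noetherian, every morphism $G\to U(\cA)$ with $G\in\cG$ factors through $G/G_{\leq-1}$, which has cells in degrees $\geq0$.
\end{lemma}
\begin{proof}
By \eqref{eq:hom} and \eqref{eq:negative} we have $\Hom_{\Mot}(G_{\leq-1},U(\cA))=0$.
\end{proof}

\begin{lemma}\label{lem:transpose}
Let $\cA$ be smooth and proper and let $g:G\to U(\cA)$ be a morphism with $G\in\cG$. There is a morphism $g^t:U(\cA)\to G^t$ with the following properties. If $G$ has layers $U(X_i)[i]$, then $G^t$ has layers $U(X_i)[-i]$. If $g$ is surjective on $HH$, resp. on $HP$, then $g^t$ is injective on $HH$, resp. on $HP$.
\end{lemma}
\begin{proof}
The assignment $\cB\mapsto\cB^\op$ preserves exact sequences and filtered colimits. So it induces an exact involution $(-)^\op$ of $\Mot$, and $U(X)^\op\simeq U(X)$. Reversing the order of the tensor factors identifies the mixed complex of $\cB^\op$, naturally in $\cB$, with the mixed complex of $\cB$ in which the sign of Connes' operator has been changed; see \cite[\S5.2]{Loday}. Hence $g^\op:G^\op\to U(\cA^\op)$ is surjective on $HH$, resp. on $HP$, whenever $g$ is. Let $g^t$ be the dual of $g^\op$. The claims follow since $U(X)$ is self-dual and since $HH$ and $HP$ commute with duals.
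\end{proof}

\section{Proof of Theorem~\ref{thm:weights}}\label{sec:weights}
The category of morphisms $G\to U(\cA)$ with $G\in\cG$ is filtered, because $\cG$ has finite colimits. Define a motive $Q$ by the triangle
\begin{equation}\label{eq:Q}
\colim_{G\to U(\cA)}G\too U(\cA)\too Q\,.
\end{equation}
The objects of $\cG$ are compact, so none of them admits a non-zero morphism to $Q$. Let us say that a dg category $\cT$ is {\em $Q$-acyclic} if $K(Q\otimes U(\cT))=0$. Smooth projective varieties are $Q$-acyclic, since their motives are self-dual. In an exact sequence of dg categories, if two terms are $Q$-acyclic then so is the third.

\begin{lemma}\label{lem:acyclic}
In the situation of Proposition~\ref{prop:devissage}, the category $\perf_Z(S,\Lambda)$ is $Q$-acyclic if $\perf(S,\Lambda/I)$ is. Moreover, every smooth quasi-projective variety is $Q$-acyclic.
\end{lemma}
\begin{proof}
Consider the motives $M$ for which the map
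$$K(M\otimes U(\perf(S,\Lambda/I)))\too K(M\otimes U(\perf_Z(S,\Lambda)))$$
is an equivalence. They form a stable subcategory of $\Mot$ closed under colimits. By Proposition~\ref{prop:devissage} it contains $U(\cA)$ and the motives of all smooth projective varieties. Hence it contains $Q$, which proves the first claim.

We prove the second claim by induction on the dimension. Let $Y$ be smooth and quasi-projective. By Hironaka's theorem it is a dense open subset of a smooth projective variety $Y_0$. Stratifying the complement, we get a chain of open subsets $Y_0\supset Y_1\supset\cdots\supset Y_m=Y$ in which each $Z_j=Y_j\setminus Y_{j+1}$ is smooth and of smaller dimension than $Y$. By the induction hypothesis and the first claim, $\perf_{Z_j}(Y_j)$ is $Q$-acyclic. Since $Y_0$ is $Q$-acyclic, \eqref{eq:localization} shows successively that all the $Y_j$ are.
\end{proof}

By \eqref{eq:smoothtest} we conclude that $\Kt(Q)=0$. Since $\Kt$ preserves colimits,
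\begin{equation}\label{eq:colimit}
V_n(\cA)\simeq\colim_{G\to U(\cA)}V_n(G)\,.
\end{equation}
By Proposition~\ref{prop:mhs} this is a filtered colimit of graded-polarizable mixed Hodge structures, and it is functorial in the motive $U(\cA)$. By Lemma~\ref{lem:truncate} every term maps to a term for which $G$ has cells in degrees $\geq0$. For such a $G$ the weights of $V_n(G)$ are $\geq-n$, and $W_{-n}V_n(G)$ is the image of $V_n(X_0)$. Finally, by \eqref{eq:hom} the morphisms $U(X_0)\to U(\cA)$ are precisely the correspondences. The theorem follows.

\section{Proof of Theorem~\ref{thm:purity}}
Finitely many correspondences from $\cA$ to smooth projective varieties can be combined into one by taking a disjoint union, and the same holds in the opposite direction. Hence every finite dimensional subspace of $H_n(\cA)$ is mapped injectively by a single correspondence $b$ from $\cA$ to a smooth projective variety $Y$.

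Let $L\subset H_n(\cA)$ be a finite dimensional subspace. By \eqref{eq:colimit} and Lemma~\ref{lem:truncate}, it is contained in the image $L'$ of $V_n(G)$ for some $G\to U(\cA)$ with cells in degrees $\geq0$. Choose $b$ injective on $L'$. Lemma~\ref{lem:strict}, applied to the composite $G\to U(\cA)\to U(Y)$, shows that $L'$ is also the image of $V_n(X_0)$. Let $a$ denote the correspondence $U(X_0)\to G\to U(\cA)$. Then $\dim L'$ is the rank of $b\circ a$ on $V_n$. This equals its rank on $HP_n$, and so
$$\dim L\leq\dim L'\leq\dim HP_n(\cA)\,.$$
Thus $H_n(\cA)$ is finite dimensional, and we may take $L=H_n(\cA)$. We do so for $n=0$ and $n=1$, and let $X$ be the disjoint union of the four varieties which occur. By Bott periodicity we obtain correspondences \eqref{eq:ab} with the required properties for all $n$.

The null classes now form the kernel of $b_\ast:V_n(\cA)\to V_n(X)$, which is a morphism of ind-mixed Hodge structures by the functoriality of \eqref{eq:colimit}. So $H_n(\cA)$ inherits a mixed Hodge structure which is independent of all choices. It is isomorphic to the image of the endomorphism $(b\circ a)_\ast$ of $V_n(X)$, and is therefore pure and polarizable of weight $-n$. Correspondences preserve null classes, and this gives the functoriality. Finally, by strictness, $\mathrm{gr}_F^p$ of the image of $(b\circ a)_\ast$ is the image of $b\circ a$ acting on $HH_{n+2p}(X)$. This action factors through $HH_{n+2p}(\cA)$, which proves \eqref{eq:bound}.

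\section{Proof of Theorem~\ref{thm:equivalence}}
Put $h:=\dim HH(\cA)$, which equals $\dim HP(\cA)$ by \eqref{eq:kaledin}. By \eqref{eq:bound} we have $\dim H(\cA)\leq h$. For any correspondences $a:X\to\cA$ and $b:\cA\to X$, the action of $b\circ a$ on $V(X)$ factors through $H(\cA)$. In view of \eqref{eq:ranks}, condition (iii) thus holds as soon as some composite $b\circ a$ has rank $h$ on $HH$ or on $HP$.

\smallskip

(ii) $\Rightarrow$ (iii). If $a$ is surjective on $HH$, then $a^t$ is injective on $HH$ by Lemma~\ref{lem:transpose}. So $a^t\circ a$ has rank $h$ on $HH$.

\smallskip

(i) $\Rightarrow$ (iii). Since $HP(\cA)$ is finite dimensional, \eqref{eq:colimit} and Lemma~\ref{lem:truncate} provide a morphism $g:G\to U(\cA)$ which is surjective on $HP$, where $G$ has cells in degrees $\geq0$. By Lemma~\ref{lem:transpose}, the morphism $g^t:U(\cA)\to G^t$ is injective on $HP$ and $G^t$ has cells in degrees $\leq0$. By Lemma~\ref{lem:strict}, the spaces $HP(G)$ and $HP(X_0)$ have the same image in $HP(G^t)$. Hence they have the same image in $HP(\cA)$. In other words, the correspondence $a:U(X_0)\to G\to U(\cA)$ is surjective on $HP$. Using Lemma~\ref{lem:transpose} again, we see that $a^t\circ a$ has rank $h$ on $HP$.

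\smallskip

(iii) $\Rightarrow$ (ii) and (iv). Let $a$ and $b$ be as in Theorem~\ref{thm:purity}. Then $b\circ a$ has rank $h$ on $V$, and hence on $HH$ and on $HP$. The last two maps factor through the $h$-dimensional spaces $HH(\cA)$ and $HP(\cA)$. Therefore
\begin{equation}\label{eq:surjinj}
\text{$a$ is surjective and $b$ is injective, both on $HH$ and on $HP$.}
\end{equation}
This gives (ii). If $x\in V_n(\cA)$ is null, then $b_\ast\ch(x)=\ch(b_\ast x)=0$ and so $\ch(x)=0$. Thus $\ch$ induces a map $H_n(\cA)\otimes\bbC\to HP_n(\cA)$. It is an isomorphism, because $b_\ast$ identifies both sides with the image $J$ of $b\circ a$ in $HP_n(X)$. Since $a$ and $b$ preserve $F$, we have
$$(b\circ a)_\ast F^pHP_n(X)\ \subset\ b_\ast F^pHP_n(\cA)\ \subset\ J\cap F^pHP_n(X)\,.$$
The outer terms agree by strictness, and they define the Hodge filtration of $H_n(\cA)$. This gives (iv).

\smallskip

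The implication (iv) $\Rightarrow$ (i) is clear. The last assertion of the theorem follows from (iv) and Theorem~\ref{thm:purity}.

\section{Proof of Corollary~\ref{cor:weil}}
Every element of a Grothendieck group of a triangulated category is the class of an object. Hence condition (ii) provides a dg functor $\Phi:\perf(X)\to\cA$ which is surjective on $HH$. Put $e:=\dim HH(X)$ and $h:=\dim HH(\cA)$. The cone of $HH(\Phi)$ has total homology of dimension $e-h$.

By To\"en's theorem \cite{Toen}, $\cA$ has a smooth and proper model over a finitely generated subring $R\subset\bbC$. After enlarging $R$, the variety $X$ has a smooth projective model and $\Phi$ is defined over $R$. The Hochschild complexes of these models are perfect over $R$ and commute with base change. Inverting an element of $R$, we may assume that their homology modules, and those of the cone of $HH(\Phi)$, are free. Let $s$ be a closed point of $\mathrm{Spec}(R)$, with residue field $\bbF_q$ of characteristic $p$. Then the Hochschild homology of $X_s$, of $\cA_s$ and of the cone $C_s$ of $U(\Phi_s)$ has dimension $e$, $h$ and $e-h$, respectively.

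Let $M$ be any of these three motives. Then $TP(M)$ is a perfect $TP(\bbF_q)$-module and $TP(M)/p\simeq HP(M)$; see \cite{BM,AMN}. Hence
$$\dim TP(M)[1/p]\leq\dim HP(M)\leq\dim HH(M)\,.$$
The space $TP(X_s)[1/p]$ is the rational crystalline cohomology of $X_s$ made $2$-periodic \cite{BMS}. Its dimension is the total Betti number of $X$, namely $e$, by \cite{KM} and smooth proper base change. Put $d:=\dim TP(\cA_s)[1/p]$, and let $r$ be the rank of $\Phi_s$ on $TP[1/p]$. The above inequality gives $d\leq h$ for $\cA_s$ and $e+d-2r\leq e-h$ for $C_s$. Hence $2r\geq d+h\geq2d$, and so $\Phi_s$ is surjective on $TP[1/p]$.

The Frobenius automorphisms are natural with respect to dg functors. So their eigenvalues for $\cA_s$ are, in each parity, among those for $X_s$. The noncommutative Weil conjecture holds for $X_s$, being equivalent to the classical one \cite{TabWeil}. Therefore it holds for $\cA_s$.

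\section{Proof of Corollary~\ref{cor:standard}}
Let $a$ and $b$ be as in Theorem~\ref{thm:purity}.

(a) The surjection $a_\ast:V_0(X)\to H_0(\cA)$ of polarizable Hodge structures splits. So every Hodge class of $H_0(\cA)$ lifts to a Hodge class of $V_0(X)$. By the Hodge conjecture the lift comes from some $y\in K_0(X)_\bbQ$, and then the given class comes from $a_\ast y\in K_0(\cA)_\bbQ$.

(b) By \cite{MT}, the endomorphism algebra of $X$ in $\NNum(\bbC)_\bbQ$ is semi-simple, and it is the quotient of $K_0(X\times X)_\bbQ$ by the classical numerical equivalence. Put $f:=b\circ a$. Semi-simple algebras are von Neumann regular, so there is $g\in K_0(X\times X)_\bbQ$ such that $fgf-f$ is numerically trivial. By hypothesis $fgf-f$ is then homologically trivial, and so it acts by zero on $HP(X)$. Using \eqref{eq:surjinj} we cancel $b$ on the left and $a$ on the right, and find that $agb$ acts as the identity on $HP(\cA)$. Categorical traces can be computed on $HP$, so $agb-\id$ is numerically trivial. Thus the numerical motive of $\cA$ is a direct summand of that of $X$.

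If $x\in K_0(\cA)_\bbQ$ is numerically trivial, then so is $b_\ast x$. By hypothesis $b_\ast x$ vanishes in $HP_0(X)$, and by \eqref{eq:surjinj} the class $x$ vanishes in $HP_0(\cA)$. This is $D_{NC}(\cA)$. The hypothesis also implies that the K\"unneth projectors of $X$ are algebraic \cite{Kleiman}. If $\pi^+$ is a rational correspondence inducing the even projector of $HP(X)$, then $a\pi^+gb$ induces the even projector of $HP(\cA)$. This is $C_{NC}(\cA)$.

\section{Proof of Theorem~\ref{thm:finite}}
Smoothness passes to localizations, so $(S,\Lambda)$ and $(S,\Lambda^\op)$ are smooth pairs. By Proposition~\ref{prop:basechange}, applied with $\cB=\perf(\bbC)$, both $\cA$ and $\cA^\op\simeq\perf(S,\Lambda^\op)$ are noetherian. Let $Q$ be the motive \eqref{eq:Q} attached to $\cA$.

We claim that $\perf_Z(S,\Lambda^\op)$ is $Q$-acyclic for every closed subset $Z\subset S$. We argue by noetherian induction, the case $Z=\emptyset$ being trivial. Give $Z$ its reduced structure and let $\eta$ be a generic point of $Z$. The fiber of $\Lambda^\op$ at $\eta$ is a finite dimensional algebra over a field of characteristic zero. Hence its radical is nilpotent and the quotient by the radical is separable. Spreading this out, we find an affine open neighborhood $S'$ of $\eta$ and a coherent two-sided ideal $I$ of $\Lambda^\op|_{S'}$ such that:
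\begin{itemize}
\item[(a)] $Z\cap S'$ is smooth;
\item[(b)] $I$ contains $I_Z\Lambda^\op$ and is nilpotent modulo $I_Z\Lambda^\op$;
\item[(c)] the quotient $\Lambda'$ of $\Lambda^\op|_{S'}$ by $I$ is locally free and separable over $Z\cap S'$.
\end{itemize}
By (c), $\Lambda'$ is an Azumaya algebra over its center, and the center is finite \'etale over $Z\cap S'$ (it may be zero). In particular $(S',\Lambda')$ is a smooth pair. The category $\perf(S',\Lambda')$ is a component of a semi-orthogonal decomposition of a Severi-Brauer scheme over the center \cite{Bernardara}. This scheme is smooth and quasi-projective. Lemma~\ref{lem:acyclic} now shows first that $\perf(S',\Lambda')$ is $Q$-acyclic, and then that $\perf_{Z\cap S'}(S',\Lambda^\op)$ is $Q$-acyclic. The claim follows from \eqref{eq:localization} and the induction hypothesis.

Taking $Z=S$ we obtain
$$\Hom_{\Mot}(U(\cA),Q)=\pi_0K(Q\otimes U(\cA^\op))=0\,.$$
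By \eqref{eq:Q} and the compactness of $U(\cA)$, the identity of $U(\cA)$ therefore factors as
$$U(\cA)\too G\too U(\cA)\qquad\text{with } G\in\cG\,.$$
By Lemma~\ref{lem:truncate} we may assume that $G$ has cells in degrees $\geq0$. For $i>0$ we have
$$\Hom_{\Mot}(U(\cA),U(X_i)[i])=K_{-i}(\cA^\op\otimes\perf(X_i))=0$$
by \eqref{eq:negative}. Hence the composite $U(\cA)\to G\to G/G_{\leq0}$ vanishes, and the first morphism lifts to $G_{\leq0}=U(X_0)$. So the identity of $U(\cA)$ factors through $U(X_0)$. By \eqref{eq:hom} this gives the required correspondences, with $X=X_0$.

The Chern character \eqref{eq:chern} of $\cA$ is then a retract of that of $X$, and so it is bijective. The remaining assertions follow from Theorem~\ref{thm:equivalence} and Corollary~\ref{cor:weil}.

\end{document}
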